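# A Zermelo navigation problem behind the ergoregion instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The light rays of a stationary spacetime are the extremals of a Zermelo navigation problem, and the ergoregion is the zone where the current is strong. Friedman argued in 1978 that an ergoregion without a horizon makes scalar waves unstable. Moschidis proved that some waves are unbounded, but obtained no rate. We prove that exponentially growing modes exist for every asymptotically flat, stationary and axisymmetric metric on an exterior domain or on $\mathbb R^n$ that has an ergoregion and timelike Killing planes. They occur for every large azimuthal number, and their number obeys a Weyl law whose constant is the volume of the elliptic extremals. For the point vortex the count is exact. Without any symmetry, abnormal extremals give exponential growth whenever a regular component of the ergoregion has nonzero Euler characteristic.

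## 1. Introduction

Friedman [7] observed that waves can have negative energy in an ergoregion. If no horizon absorbs them, they can only radiate positive energy to infinity, and so they should grow. The spacetimes concerned are $\mathbb R\times\Sigma$ with a metric
$$
g=a^2\big(-dt^2+h(dx-W\,dt,\;dx-W\,dt)\big), \tag{1}
$$
where the function $a>0$, the Riemannian metric $h$ and the vector field $W$ do not depend on $t$. The *ergoregion*, where $\partial_t$ is spacelike, is $\mathcal S:=\{|W|>1\}$.

The pair $(h,W)$ also defines a Zermelo problem: a ship with $\dot x=W+u$, $|u|\le1$, is steered in minimum time. Its extremals are the integral curves of
$$
\mathbf H(x,p):=p\cdot W(x)+|p|,
$$
and they are the light rays of (1), see [9]. Bonnard, Cots and Wembe [3] studied the point vortex $W=\mu r^{-2}\partial_\theta$ in the Euclidean plane. They sort the extremals by the sign of $\mathbf H$, show that the abnormal ones never enter the weak current, and use the Clairaut integral as a parameter. They obtain existence of minimizers by confining the relevant curves to a compact set. We adopt their classification of the extremals and study waves, which are not considered in [3].

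The strongest rigorous form of Friedman's instability known to us is due to Moschidis [15]. In a broader geometric setting, and under a unique continuation hypothesis, he found smooth solutions of $\Box_g\varphi=0$ with unbounded local energy. His proof is by contradiction and gives neither a rate nor a mode. For axisymmetric metrics, exponentially growing modes have been predicted since the WKB analysis of Comins and Schutz [4]. They have been computed numerically for the vortex [16] and for Kerr with a reflecting surface [14]. Growing modes were constructed rigorously on certain black holes, with a mass term or a negative cosmological constant [5, 19]. To our knowledge, their existence for general horizonless axisymmetric metrics has remained open.

Our aim is to prove that these modes exist and to count them. Elliptic extremals are useless for time minimization, but they carry the negative energy. Once the Clairaut integral is fixed they fill a bounded set, so the energy has finitely many negative squares and Pontryagin's invariant subspace theorem applies. Such use of indefinite metrics is classical for Klein–Gordon equations [8, 13]. The underlying principle, that dissipation destabilizes negative energy, goes back to Kelvin and Tait. The main additional difficulty is that Jordan blocks at frequency zero could absorb the negative squares.

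Section 2 states the main theorem and reduces it to a question at frequency zero. Section 3 answers that question, treats two examples, and proves the result without symmetry.

## 2. Existence results and Pontryagin's invariant subspace theorem

### 2.1. Existence of growing modes

Let $n\ge2$ and let $\Sigma=\mathbb R^n\setminus\mathcal O$ be connected, where $\mathcal O$ is a bounded open set with smooth boundary, possibly empty. All data are smooth on $\Sigma$. We write $f\in S^{-\delta}$ if $\partial^\alpha f=O(|x|^{-\delta-|\alpha|})$ for every $\alpha$. We assume throughout:

**(A1)** $W$ is tangent to $\partial\Sigma$, and $a-1,\ h_{ij}-\delta_{ij},\ W^i\in S^{-\delta}$ for some $\delta>0$.

We impose the Dirichlet or the Neumann condition on $\partial\Sigma$, and write $H^1_b$ for $H^1_0$ or $H^1$ accordingly. Pointwise norms refer to $h$. The $L^2$ product and the divergence refer to the measure $a^{n-1}d\mathrm{vol}_h$. The wave equation reads
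$$
\langle\varphi_{tt}+G\varphi_t,\psi\rangle+q(\varphi,\psi)=0\qquad(\psi\in H^1_b), \tag{2}
$$
where
$$
G:=2W+\operatorname{div}W,\qquad q(u,\psi):=\langle\nabla u,\nabla\psi\rangle-\langle Wu,W\psi\rangle .
$$
For data $(u,v)=(\varphi,\varphi_t)$ there are two energies,
$$
E(u,v):=\|v\|^2+q(u,u),\qquad \mathcal E(u,v):=\|v+Wu\|^2+\|\nabla u\|^2 .
$$
They correspond to the multipliers $\partial_t$ and $\partial_t+W$. The second field is timelike and tangent to the boundary, so the mixed problem is well posed. The standard energy identities show that $E$ is conserved and that
$$
|\tfrac{d}{dt}\mathcal E|\le2C_0\,\mathcal E \tag{3}
$$
for some $C_0>0$. We write $\mathcal E_K$ for the part of $\mathcal E$ carried by a set $K$, and abbreviate $q(u,u)$ to $q(u)$.

Let $\Phi:=x_1\partial_2-x_2\partial_1=\partial_\theta$. Away from the axis, decompose $W=\Omega\Phi+W^\perp$ orthogonally and put $w:=|W^\perp|$. On the axis put $w:=|W|$. Until Section 3.5 we also assume:

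**(A2)** The rotations generated by $\Phi$ preserve $\Sigma,a,h,W$.

**(A3)** $w<1$ everywhere.

Assumption (A3) says that the span of $\partial_t$ and $\Phi$ contains a timelike vector at each point. It is automatic for circular metrics, where $W=\Omega\Phi$.

Fix an integer $m\ne0$. Let $X_m$ be the completion of $\{u\in H^1_b:\Phi u=imu\}$ for the norm $\|\nabla u\|$. Since $|m||u|\le|\Phi||\nabla u|$, every compact $B\subset\Sigma$ has a constant $C_B$, independent of $m$, such that
$$
\|u\|_{L^2(B)}\le C_B|m|^{-1}\|\nabla u\|\qquad(u\in X_m). \tag{4}
$$
Let $\mathcal H_m:=X_m\times\{v\in L^2:\Phi v=imv\}$, with the Hilbert norm $\mathcal E^{1/2}$. The equation defines a strongly continuous group $U(t)=e^{tZ}$ on $\mathcal H_m$, and (3) gives
$$
|\operatorname{Re}\langle Zx,x\rangle_{\mathcal E}|\le C_0\,\mathcal E(x). \tag{5}
$$
For $x=(u,v)$ in the domain of $Z$ we have $Zx=(v,v')$, with $v\in H^1_b$ and
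$$
\langle v'+Gv,\psi\rangle+q(u,\psi)=0\qquad(\psi\in H^1_b). \tag{6}
$$
An eigenvalue $s$ of $Z$ with $\operatorname{Re}s>0$ gives a *growing mode* $e^{st}u(x)$ of finite energy. Let $N_m$ be the total algebraic multiplicity of such eigenvalues. Let $\kappa_m$ be the number of negative squares of $q$ on $X_m$.

**Theorem 2.1.** *Assume (A1)–(A3) and $\mathcal S\neq\emptyset$.*

1. *For every $m\neq0$ we have $N_m\le\kappa_m<\infty$. Equality holds if $q$ is nondegenerate on $X_m$. It holds for all $m\ne0$ if $W=\Omega\Phi$ and $\Omega$ does not change sign.*

2. *As $|m|\to\infty$, we have $N_m=(\Lambda+o(1))\,|m|^{n-1}$, where*
$$
\Lambda:=\frac{b_{n-1}}{(2\pi)^n}\int_{\mathcal S}\frac{(|W|^2-1)^{(n-1)/2}}{|\Phi|^{n}(1-w^2)^{n/2}}\,d\mathrm{vol}_h>0
$$
*and $b_{n-1}$ is the volume of the unit ball of $\mathbb R^{n-1}$. In particular, there is a smooth growing mode for every sufficiently large $|m|$.*

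3. *There are $\sigma>0$, a compact set $K$ and a closed hyperplane of $H^1_b\times L^2$ such that every solution with data outside the hyperplane satisfies $\mathcal E_K(t)\ge e^{\sigma t}$ for all large $t$. Some smooth compactly supported data lie outside the hyperplane.*

The equation is real, so we may take $m>0$. Constants denoted by $c$ or $C$ never depend on $m$.

### 2.2. Classification of the extremals and confinement

As in [3], an extremal is called *hyperbolic*, *abnormal* or *elliptic* according as $\mathbf H>0$, $\mathbf H=0$ or $\mathbf H<0$. By the Cauchy–Schwarz inequality, the last two types stay in $\{|W|\ge1\}$. The symbol of $q$ is
$$
Q(p):=|p|^2-(p\cdot W)^2=\mathbf H(x,p)\,\mathbf H(x,-p),
$$
which is negative exactly when $p$ or $-p$ is elliptic.

By (A1) and (A3), we can fix $\varepsilon>0$ such that $K:=\{|W|\ge1-\varepsilon\}$ is compact and misses the axis. The next lemma is the counterpart for waves of the confinement of elliptic extremals.

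**Lemma 2.2.** *For $u\in X_m$ we have $q(u)\ge c\|\nabla u\|^2-Cm^2\|u\|^2_{L^2(K)}$.*

*Proof.* Outside $K$ we have $|Wu|\le(1-\varepsilon)|\nabla u|$. On $K$ we have $|Wu|\le m|\Omega||u|+w_0|\nabla u|$, where $w_0:=\max_Kw<1$. Hence $|Wu|^2\le\frac12(1+w_0^2)|\nabla u|^2+Cm^2|u|^2$ on $K$. Integration gives the claim. ∎

The restriction $X_m\to L^2(K)$ is compact. The bounded self-adjoint operator representing $q$ on $X_m$ therefore has its essential spectrum in $[c,\infty)$. So $\kappa_m$ is finite, and the kernel of $q$ has a finite dimension $k_m$.

The radical of $E$ on $\mathcal H_m$ is $\mathcal R:=\ker q\times\{0\}$. The quotient $\mathcal H_m/\mathcal R$ is a *Pontryagin space* of index $\kappa_m$. This means that the form $E$ on it is represented by a bounded, boundedly invertible operator whose negative spectral subspace has dimension $\kappa_m$.

We note that
$$
\ker Z=\mathcal R. \tag{7}
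$$
Indeed, (6) gives $\ker Z\subset\mathcal R$. Conversely, $\mathcal R$ is finite dimensional and invariant under $U(t)$, hence under $Z$. For $(u,0)\in\mathcal R$, the vector $Z(u,0)=(0,v')$ lies in $\mathcal R$, so it vanishes.

### 2.3. Absence of nonzero real frequencies

We use the following Rellich-type theorem.

**Theorem 2.3** (Ikebe and Uchiyama [11]). *Let a symmetric matrix $B$, a vector $A$ and a function $P$ be real and smooth for large $|x|$, with $B-I,A,P\in S^{-\delta}$. Let $\lambda>0$. Every $H^1$ solution of*
$$
-(\nabla+iA)\cdot B(\nabla+iA)u+Pu=\lambda u
$$
*in a neighborhood of infinity vanishes for large $|x|$.*

**Lemma 2.4.** *Eigenvectors of $Z$ with nonzero eigenvalue are smooth, and $Z$ has no eigenvalue in $i\mathbb R\setminus\{0\}$.*

*Proof.* Let $Z(u,v)=s(u,v)$ with $s\neq0$. Then $v=su$, so $u\in H^1_b$ and
$$
q(u,\psi)+\langle(s^2+sG)u,\psi\rangle=0 .
$$
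For any constant $M$ we may add $M(\langle\Phi u,\Phi\psi\rangle-m^2\langle u,\psi\rangle)$, which is zero. The principal symbol becomes $Q(p)+M(p\cdot\Phi)^2$. Now $Q$ is positive definite outside $K$, and on $K$ we have $Q(p)\ge(1-w_0^2)|p|^2$ whenever $p\cdot\Phi=0$. The new symbol is therefore positive definite for large $M$.

Thus $u$ solves a scalar elliptic equation with smooth coefficients and real principal part. It is smooth up to the boundary. By Aronszajn's theorem [1], it vanishes identically if it vanishes on an open set.

Now let $s=-i\omega$ with $\omega$ real and nonzero. Write the measure as $\varrho\,dx$. For large $|x|$ the equation has the form of Theorem 2.3, with
$$
B^{jk}=\varrho\,(h^{jk}-W^jW^k),\quad BA=\omega\varrho W,\quad P=\omega^2(1-\varrho)-A\cdot BA,\quad\lambda=\omega^2 .
$$
So $u$ vanishes near infinity, and hence everywhere. ∎

### 2.4. The invariant subspace

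**Theorem 2.5** (Pontryagin, Krein, Iohvidov; see [12]). *Let $V$ be a bounded invertible operator preserving the form of a Pontryagin space of index $\kappa$. Then $V$ has a nonpositive invariant subspace of dimension $\kappa$ on which all its eigenvalues have modulus at least one.*

**Proposition 2.6.** *There is a finite dimensional $Z$-invariant subspace $\mathcal N_0$, with $\mathcal R\subset\mathcal N_0\subset\mathcal H_m$, on which $Z$ is nilpotent and $E\le0$, and such that*
$$
\kappa_m+k_m-\dim\mathcal N_0\le N_m\le\kappa_m. \tag{8}
$$

*Proof.* Let $x$ be a finite sum of generalized eigenvectors with $\operatorname{Re}s>0$. Then $U(t)x\to0$ as $t\to-\infty$, so $E(x)=0$. By (7), the space of such $x$ meets $\mathcal R$ trivially. It thus embeds as a nonpositive subspace of $\mathcal H_m/\mathcal R$, which gives $N_m\le\kappa_m$.

For $\lambda>C_0$, consider
$$
V:=(Z+\lambda)(Z-\lambda)^{-1}=I+2\lambda(Z-\lambda)^{-1}.
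$$
This operator is bounded and invertible, and it equals $-I$ on $\mathcal R$. It preserves $E$, because $Z$ is skew for $E$. Apply Theorem 2.5 on the quotient, and let $\mathcal N\subset\mathcal H_m$ be the preimage of the subspace obtained. Then $\dim\mathcal N=\kappa_m+k_m$, and $E\le0$ on $\mathcal N$.

The injective operator $(Z-\lambda)^{-1}$ maps $\mathcal N$ into itself, hence onto itself. So $\mathcal N$ lies in the domain of $Z$ and is $Z$-invariant. Each eigenvalue $s$ of $Z|_{\mathcal N}$ satisfies $|s+\lambda|\ge|s-\lambda|$, that is, $\operatorname{Re}s\ge0$. By Lemma 2.4, either $\operatorname{Re}s>0$ or $s=0$. We take for $\mathcal N_0$ the generalized kernel of $Z|_{\mathcal N}$. ∎

*Proof of Theorem 2.1(1).* By (8), it suffices to show that $\mathcal N_0=\mathcal R$ in the two cases stated. If $q$ is nondegenerate, $Z$ is injective by (7), and $\mathcal N_0=0$.

Let $W=\Omega\Phi$ with $\Omega$ of one sign, and suppose that $\mathcal N_0\neq\mathcal R$. Then there is $x=(u,v)$ with $Zx=(v,0)\in\mathcal R\setminus\{0\}$. Here $v\in H^1_b\cap\ker q$ and $G=2im\Omega$. Taking $\psi=v$ in (6) gives $\int\Omega|v|^2=0$. Hence $Wv=im\Omega v=0$, and $\|\nabla v\|^2=q(v)=0$. This contradicts $v\ne0$. ∎

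## 3. Micro-local analysis and the number of growing modes

### 3.1. The volume of the elliptic extremals

Choose
$$
B:=\Sigma\cap\{x_1^2+x_2^2\ge\epsilon^2,\ |x|\le R\},
$$
with $\epsilon$ small and $R$ large, so that $B$ contains a neighborhood of $K$ in $\Sigma$. For generic $\epsilon$, the interior $Y\subset\mathbb R^{n-1}$ of the meridian section of $B$ is a finite union of bounded Lipschitz domains.

We use Weyl's law in the following standard form, obtained by Dirichlet–Neumann bracketing (see [2]). Let $\gamma>0$, $A$, $P$ and $\varrho>0$ be real and smooth on $\overline Y$, and let $D=-i\nabla$. Consider the form
$$
\int_Y\big(|\hbar Df-Af|^2_\gamma+P|f|^2\big)\varrho\,dy .
$$
Both on $H^1(Y)$ and on $C_c^\infty(Y)$, its number of negative squares is
$$
(2\pi\hbar)^{1-n}\big(\operatorname{vol}\{(y,\eta):|\eta-A|_\gamma^2+P<0\}+o(1)\big)\qquad(\hbar\to0).
$$

**Lemma 3.1.** *We have $\kappa_m=(\Lambda+o(1))m^{n-1}$. Moreover, $q$ is negative definite on a subspace of $X_m$ of dimension $(\Lambda+o(1))m^{n-1}$ made of smooth functions supported in the interior of $B$.*

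*Proof.* The integrand of $q$ is nonnegative outside $B$. So $\kappa_m$ lies between the numbers of negative squares of the integral over $B$ for $u=e^{im\theta}f(y)$, with $f\in C_c^\infty(Y)$ and with $f\in H^1(Y)$. After division by $m^2$, this integral has the form above, with $\hbar=1/m$. Its symbol is $Q$ restricted to $\{p\cdot\Phi=1\}$.

To compute the volume, write $p=\Phi^\flat/|\Phi|^2+\eta$ with $\eta\cdot\Phi=0$. Then
$$
Q=|\Phi|^{-2}+|\eta|^2-(\Omega+\eta\cdot W^\perp)^2 .
$$
In an orthonormal frame, the quadratic part in $\eta$ is positive definite with determinant $1-w^2$. The minimum over $\eta$ is
$$
P=\frac1{|\Phi|^2}-\frac{\Omega^2}{1-w^2}=\frac{1-|W|^2}{|\Phi|^2(1-w^2)} .
$$
The set $\{Q<0\}$ is therefore empty over points outside $\mathcal S$. Over a point of $\mathcal S$ it is an ellipsoid of volume $b_{n-1}|P|^{(n-1)/2}(1-w^2)^{-1/2}$. We integrate this against the volume of the quotient metric. Since the orbits have length $2\pi|\Phi|$, the result is $(2\pi)^{n-1}\Lambda$. ∎

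**Remark 3.2.** The number $(2\pi)^{n-1}\Lambda$ is the Liouville volume, modulo rotations, of the elliptic covectors with Clairaut integral $\pm1$.

### 3.2. The zero frequency

A bound on $k_m$ would not suffice in (8), since Jordan chains at zero may be long. We control them with the uniform estimate (5).

**Proposition 3.3.** *We have $\dim\mathcal N_0=o(m^{n-1})$.*

*Proof.* Put $d:=\dim\mathcal N_0$ and $Z_0:=Z|_{\mathcal N_0}$.

**Step 1: $Z_0$ is uniformly bounded on half of the space.** In a suitable $\mathcal E$-orthonormal basis, $Z_0$ is strictly upper triangular. By (5), $\|Z_0+Z_0^*\|\le2C_0$. The Hilbert–Schmidt norms therefore satisfy
$$
\|Z_0\|_{\rm HS}^2=\tfrac12\|Z_0+Z_0^*\|_{\rm HS}^2\le2C_0^2\,d .
$$
At most $d/2$ singular values of $Z_0$ can exceed $2C_0$. So there is a subspace $\mathcal M\subset\mathcal N_0$, with $\dim\mathcal M\ge d/2$, on which $\mathcal E(Zx)\le4C_0^2\,\mathcal E(x)$.

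**Step 2: elements of $\mathcal M$ are almost stationary.** Let $x=(u,v)\in\mathcal M$ and $Zx=(v,v')$. Since $E(x)\le0$, we have
$$
\|v\|^2\le-q(u)\le C\|\nabla u\|^2 .
$$
Thus $x\mapsto u$ is injective on $\mathcal M$, and $\mathcal E(x)\le C\|\nabla u\|^2$. Call its image $\mathcal U$.

Step 1 gives $\|\nabla v\|+\|v'\|\le C\|\nabla u\|$, whence $\|v'+Gv\|\le C\|\nabla u\|$. By (6) and (4), for every $u\in\mathcal U$ and every $\psi\in X_m$ supported in $B$,
$$
q(u)\le0,\qquad |q(u,\psi)|\le\frac Cm\|\nabla u\|\,\|\nabla\psi\| . \tag{9}
$$

**Step 3: counting.** For small $|\tau|$, the current $W_\tau:=(1-\tau)^{-1/2}W$ satisfies (A1)–(A3), and $\{|W_\tau|\ge1\}\subset K$. Its form is
$$
(1-\tau)^{-1}\big(q(u)-\tau\|\nabla u\|^2\big).
$$
Its constant $\Lambda_\tau$ tends to $\Lambda$ as $\tau\to0$, by dominated convergence.

Fix a small $\tau>0$. Lemma 3.1 for $W_{-\tau}$ gives a space $\mathcal F$ of functions supported in $B$, of dimension $(\Lambda_{-\tau}+o(1))m^{n-1}$, on which $q(\psi)\le-\tau\|\nabla\psi\|^2$. Let $u\in\mathcal U$ and $\psi\in\mathcal F$. From $q(\psi)=q(u+\psi,\psi)-q(u,\psi)$ and (9) we get
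$$
\tau\|\nabla\psi\|\le C\|\nabla(u+\psi)\|+\frac Cm\|\nabla u\| .
$$
Since $\|\nabla u\|\le\|\nabla(u+\psi)\|+\|\nabla\psi\|$, it follows for large $m$ that
$$
\|\nabla u\|+\|\nabla\psi\|\le C_\tau\|\nabla(u+\psi)\| .
$$
In particular, the sum $\mathcal U+\mathcal F$ is direct. Using (9) again,
$$
q(u+\psi)\le2|q(u,\psi)|\le\frac{C'_\tau}{m}\|\nabla(u+\psi)\|^2 .
$$
For large $m$, the form $q-\tau\|\nabla\cdot\|^2$ is thus negative definite on $\mathcal U\oplus\mathcal F$. Lemma 3.1 for $W_\tau$ then gives
$$
\frac d2+\dim\mathcal F\le(\Lambda_\tau+o(1))\,m^{n-1}.
$$
Hence $\limsup_{m\to\infty} d/m^{n-1}\le2(\Lambda_\tau-\Lambda_{-\tau})$. Letting $\tau\to0$ ends the proof. ∎

### 3.3. End of the proof of Theorem 2.1

Assertion (2) follows from (8), Lemma 3.1 and Proposition 3.3. The modes are smooth by Lemma 2.4.

For (3), apply (2) to $-W$, which amounts to reversing time. We obtain a nonzero $y=(u,-su)\in H^1_b\times L^2$ with $U(-t)y=e^{st}y$ and $\sigma:=\operatorname{Re}s>0$. Write $E(\cdot,\cdot)$ for the Hermitian form associated with $E$. For any data $x\in H^1_b\times L^2$, conservation gives
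$$
e^{\sigma t}|E(x,y)|=|E(U(t)x,y)|\le C\,\mathcal E(U(t)x)^{1/2}.
$$
Outside $K$, the density of $E$ dominates a positive multiple of the density of $\mathcal E$. Consequently $\mathcal E\le C(|E|+\mathcal E_K)$. If $E(x,y)\neq0$, it follows that $\mathcal E_K(t)\ge c_xe^{2\sigma t}$ for large $t$, with $c_x>0$.

The required hyperplane is $\{x:E(x,y)=0\}$. It does not contain $(0,v)$ when $v$ is a test function with $\langle v,u\rangle\neq0$. ∎

### 3.4. Examples

**Example 1: the point vortex.** Let $\Sigma=\{r\ge r_0\}\subset\mathbb R^2$, with $a=1$, the Euclidean metric $h$ and $W=\mu r^{-2}\partial_\theta$. This is the current of [3] around a reflecting core, and (1) is the acoustic metric of [16].

**Corollary 3.4.** *For every $m\ne0$, $N_m$ equals the number of zeros in $(0,|m\mu|/r_0)$ of the Bessel function $J_{|m|}$ (Dirichlet case) or of its derivative $J'_{|m|}$ (Neumann case).*

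*Proof.* Theorem 2.1(1) gives $N_m=\kappa_m$; its proof did not use $\mathcal S\ne\emptyset$. For $\mu\neq0$, the substitution $\rho=|m\mu|/r$ turns $q$ into
$$
2\pi\int_0^{|m\mu|/r_0}\Big(|f'|^2+\Big(\frac{m^2}{\rho^2}-1\Big)|f|^2\Big)\rho\,d\rho .
$$
This is the form of $-\Delta-1$ on a disc of radius $|m\mu|/r_0$, in the angular sector $m$. Its negative eigenvalues correspond to the stated zeros. For $\mu=0$ both counts vanish. ∎

These thresholds agree with the stationary solutions found by Hod [10]. For $\ell:=|\mu|/r_0>1$, we find
$$
\pi\Lambda=\sqrt{\ell^2-1}-\arccos(1/\ell).
$$

**Example 2: Kerr with a reflecting surface.** Take a rotating Kerr exterior of mass $M$ in Boyer–Lindquist coordinates, restricted to $r\ge r_0$, where $r_+<r_0<2M$. The metric is circular, $\Omega$ has one sign, and the ergoregion is nonempty. So $N_m=\kappa_m$ for all $m\neq0$, and $N_m\sim\Lambda m^2$. The instability seen numerically in [14] therefore occurs for every nonzero spin and every such $r_0$.

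### 3.5. Abnormal extremals and growth without symmetry

We now assume only (A1).

**Theorem 3.5.** *Let $D$ be the closure of a component of $\mathcal S$. Assume that $D$ lies in the interior of $\Sigma$, that $d|W|\neq0$ on $\partial D$, and that $\chi(D)\neq0$. Then there are $\beta>0$ and compactly supported data of finite energy such that*
$$
\limsup_{t\to\infty}e^{-\beta't}\,\mathcal E(t)=\infty\qquad\text{for every }\beta'<\beta .
$$

*Proof.* Let $\nu$ be the outward unit normal of $\partial D$. Suppose that $W\ne\nu$ everywhere on $\partial D$. Both are unit vectors there, so $(1-\tau)W-\tau\nu$ never vanishes for $0\le\tau\le1$. We can then modify $W$ in a collar to obtain a field on $D$ with no zero that equals $-\nu$ on the boundary. The Poincaré–Hopf theorem gives $\chi(D)=0$, a contradiction.

Hence $W(x_0)=\nu(x_0)$ at some $x_0\in\partial D$. At this point $d|W|=-\beta\nu^\flat$ with $\beta>0$. In terms of the Levi-Civita connection of $h$, the extremal equations are
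$$
\dot x=W+\frac{p^\sharp}{|p|},\qquad\frac{Dp}{dt}=-p\cdot\nabla_{(\cdot)}W .
$$
They have the solution $x(t)=x_0$, $p(t)=-e^{\beta t}\nu^\flat$. This is an abnormal extremal along which the ship stands still. The energy of the corresponding null geodesic, measured by $\partial_t+W$, is $\mathbf H-p\cdot W=|p|=e^{\beta t}$.

Fix a small ball $B_0$ around $x_0$, and let $T>0$. We use the Gaussian beams of Ralston [17], whose energy was computed by Sbierski [18]. Along a null geodesic they provide smooth functions $\varphi_j$, supported in a prescribed neighborhood of it, such that $\Box_g\varphi_j\to0$ in $L^2$ for $0\le t\le T$ and the energy of $\varphi_j$ converges to that of the geodesic.

In our case, $\varphi_j$ is supported in $[0,T]\times B_0$, and its energy $\mathcal E$ tends to $1$ at time $0$ and to $e^{\beta T}$ at time $T$. By (3) and Duhamel's formula, the exact solutions with the same data have the same limits. Therefore
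$$
\sup\ \mathcal E(T)/\mathcal E(0)\ge e^{\beta T},
$$
where the supremum is over data in $H^1_0(B_0)\times L^2(B_0)$. On this space, $\mathcal E^{1/2}$ is a Hilbert norm. For each rational $\beta'<\beta$, the Banach–Steinhaus theorem gives a residual set of data with $\sup_{t\geq0}e^{-\beta't}\mathcal E(t)=\infty$. Any element of the intersection of these sets proves the theorem. ∎

**Remark 3.6.** Points where the current crosses $\partial\mathcal S$ normally are familiar from Eskin's work on analogue black holes [6]. Under (A2) and (A3), the field $\Phi$ is tangent to $\partial D$ and has no zero on $D$, so $\chi(D)=0$. Theorems 2.1 and 3.5 thus cover disjoint situations.

## 4. Conclusion

Under (A1)–(A3), every ergoregion produces infinitely many exponentially growing modes, counted asymptotically by the elliptic extremals of the Zermelo problem. Generic solutions have exponentially growing local energy. Without symmetry, a regular ergoregion component of nonzero Euler characteristic, such as a ball, forces exponential growth through an abnormal extremal.

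Theorem 3.5 gives finite-energy solutions, and we do not claim that they are smooth or that they are modes. We have not decided whether growth is always exponential when neither theorem applies, for instance for a toroidal ergoregion without symmetry. The dependence of the growth rates on $m$ predicted in [4], and the electromagnetic case considered by Friedman, are not treated here.
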